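# Skein algebras of all types: polyhedral bases, finite generation over every ring, and closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frohman and Sikora gave coordinates for a basis of the SL₃-skein algebra of a marked surface and proved that this algebra is finitely generated. We extend both results to every simply connected simple group and every ground ring, with no restriction on the quantum parameter. We also obtain finite presentation and the Noetherian property. We then prove that the generic skein algebra of a closed surface of genus at least two is a domain in every type. In these genera, this answers a question of Baseilhac, Faitg and Roche.

## 1. Introduction

Let $G$ be a simply connected simple group. Put $\mathbb A=\mathbb Z[v^{\pm1}]$, $K=\mathbb Q(v)$ and $q=v^D$, where the positive integer $D$ clears the denominators of the invariant form on the weight lattice. For a marked surface $\Sigma$, let $\mathrm{Sk}(\Sigma)$ be the skein algebra over $\mathbb A$ with tilting modules as colours (§2). For a commutative $\mathbb A$-algebra $R$, put $\mathrm{Sk}_R=\mathrm{Sk}\otimes R$.

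For $SL_n$ this is the algebra of Cautis–Kamnitzer–Morrison webs. For $SL_3$ it includes the algebra of [FS].

### Previous results

- For $SL_2$, finite generation is due to Bullock [Bu]. The Noetherian and domain properties, including for closed surfaces, are proved in [PS].
- For $SL_3$, Frohman and Sikora [FS] proved finite generation over any ring and constructed coordinates. See [DS] for related coordinates, and [Hi] for the domain property on punctured surfaces.
- For all $G$, Baseilhac, Faitg and Roche [BFR1] proved finite generation and the Noetherian property **over the field $\mathbb C(v)$**, and the domain property for non-closed surfaces. They note that the integral graph algebra is finitely generated and Noetherian in genus zero, and expect the same in higher genus. They leave open whether the skein algebra of a closed surface is a domain.
- At odd roots of unity, [GaJS] and [BFR2] describe the graph algebras. The latter also treats their invariants under the small quantum group. These are larger than the skein algebra, whose study is deferred there.
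- Lê and Yu [LY] proved that *stated* $SL_n$-skein algebras of surfaces with a stated boundary edge are free, finitely generated domains over any domain. This does not cover unmarked surfaces.

### New results

**Theorem A.** *Let $\Sigma$ be a marked surface with nonempty boundary. There are a rational polyhedral cone with monoid of lattice points $\Lambda$, a well-ordering of $\Lambda$ compatible with addition, and an $\mathbb A$-basis $(b_k)_{k\in\Lambda}$ of $\mathrm{Sk}(\Sigma)$ such that*
$$b_kb_{k'}\in \mathbb A^\times\, b_{k+k'}+\sum_{j<k+k'}\mathbb A\,b_j. \tag{1}$$

A point of $\Lambda$ consists of a dominant weight on each edge of a spine and a point of a Berenstein–Zelevinsky string polytope at each vertex.

**Theorem B.** *For every $G$, every marked surface $\Sigma$ (closed or not), and every commutative $\mathbb A$-algebra $R$:*

1. *$\mathrm{Sk}_R(\Sigma)$ is finitely presented. It is spanned by the ordered monomials in a finite set of generators independent of $R$.*
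2. *It is left and right Noetherian if $R$ is Noetherian.*
3. *If $\partial\Sigma\neq\emptyset$, it is a free $R$-module, and it is a domain if $R$ is a domain.*

This includes all roots of unity and all characteristics. It also confirms the expectation in [BFR1] about integral forms (§4).

**Theorem C.** *Let $\Sigma$ be closed of genus $g\ge2$. There is a number $p_0$, depending on the algebra $\mathrm{Sk}(\Sigma)$, with the following property. Let $\Bbbk$ be a field of characteristic zero in which $v$ is either transcendental over $\mathbb Q$, or a root of unity of order $p^j$ with $p\geq p_0$ prime and $j\ge1$. Then $\mathrm{Sk}_\Bbbk(\Sigma)$ is a Noetherian domain, and hence an Ore domain.*

We do not prove the domain property for the closed torus, or for closed surfaces at other values of $v$.

The choice of integral form matters. The paper [FS] treats the case $n=3$ of Sikora's algebras of $n$-valent webs [Si], and the literal extension of its theorem to those algebras is false.

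**Proposition D.** *If $n\ge4$ and $H_1(\Sigma;\mathbb Z)\neq0$, Sikora's $SU_n$-skein algebra of $\Sigma$ over $\mathbb Z[q^{\pm1/n}]$ is neither finitely generated nor Noetherian.*

### Sources of the methods

Degeneration by string parameters is due to Caldero [Ca]. Manon [Ma] applied it to classical character varieties of free groups. Our spanning argument is modelled on the cellular structure of tilting modules [AST]. Theorem C uses quantum Hamiltonian reduction [BBJ, BFR1] and its compatibility with the quantum Frobenius [GaJS]. To these we add a depth argument, and a reduction modulo $p$ under which a $p^j$-th root of unity becomes $1$.

## 2. Definitions and standard facts

### 2.1. Tilting modules

Let $U$ be Lusztig's divided power quantum group over $\mathbb A$. Its negative part $U^-$ is generated by the $F_i^{(a)}$. Until §4, a *module* is an integrable weight module that is free of finite rank over $\mathbb A$. Modules form a ribbon category.

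Write $\Delta(\lambda)$ for the Weyl module of dominant highest weight $\lambda$. Put $\lambda^*=-w_0\lambda$ and $|\lambda|=\langle\lambda,2\rho^\vee\rangle$. The *height* of a module is the maximum of $|\kappa|$ over its weights $\kappa$.

A module is *Weyl-filtered* if it has a finite filtration with Weyl modules as quotients. It is *tilting* if both it and its dual are Weyl-filtered. A *$\lambda$-object* is a tilting module whose weights are all $\le\lambda$ and whose $\lambda$-weight space has rank one. We use the following facts.

- **(W1)** Tensor products of Weyl-filtered modules are Weyl-filtered.
- **(W2)** $\mathrm{Ext}^1(\Delta(\lambda),\Delta(\kappa)^*)=0$ for all dominant $\lambda,\kappa$.
- **(W3)** $\lambda$-objects exist. In any $\lambda$-object $X$, the highest weight line generates a copy of $\Delta(\lambda)$. This copy contains the lowest weight line, and $X/\Delta(\lambda)$ is Weyl-filtered of height less than $|\lambda|$.

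For (W1) see [Lu1, §§27.1–27.3]. Facts (W2) and (W3) are the theory of tilting objects over a Noetherian base [Ro, §4.1], applied to the finite quotients of $\dot U$ in [Lu1, Ch. 29]. Finitely generated projective $\mathbb A$-modules are free, by Swan's theorem.

The dual of a $\lambda$-object is a $\lambda^*$-object. The tensor product of a $\lambda$-object and a $\lambda'$-object is a $(\lambda+\lambda')$-object.

Fix a full category $\mathcal T$ of tilting modules that is closed under tensor products and duals and contains a $\lambda$-object $T(\lambda)$ for every $\lambda$, with $T(0)=\mathbb A$. One may take all tilting modules. For $SL_n$ one may take tensor products of quantum exterior powers and their duals. This is the web category of [CKM]; its presentation over $\mathbb A$ is proved in [El]. For $n=3$ it is Kuperberg's spider [Ku].

### 2.2. Skein algebras

A *marked surface* is a compact connected oriented surface with finitely many marked boundary points, each declared *stated* or *decorated*. Punctures are regarded as unmarked boundary circles. Put
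$$H_0(X)=\mathrm{Hom}_U(X,\mathbb A),\qquad H_{\rm st}(X)=\mathrm{Hom}_{\mathbb A}(X,\mathbb A),$$
$$H_{\rm dec}(X)=\{f\in H_{\rm st}(X): fF_i=0\text{ for all }i\}\cong\bigoplus_\kappa \mathrm{Hom}_U(X,\Delta(\kappa)^*).$$

A *skein* is a $\mathcal T$-coloured ribbon graph in $\Sigma\times[0,1]$ whose ends lie side by side on short intervals at the marked points. At each marked point it carries a *state* in $H_{\rm st}(X)$ or $H_{\rm dec}(X)$, according to the type of the point. Here $X$ is the tensor product of the colours ending there.

The module $\mathrm{Sk}(\Sigma)$ is spanned by isotopy classes of skeins, subject to three kinds of relations:

- linearity in the states;
- the Reshetikhin–Turaev relations in balls;
- absorption of a coupon next to a marked point into the state.

The product $xy$ stacks $x$ above $y$, juxtaposes the ends, and tensors the states.

Every simple module over $K$ is a summand of some $T(\lambda)_K$. So over $\mathbb C(v)$ we recover the skein and stated skein algebras of [BFR1].

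For $SL_3$ with all points decorated, we recover the reduced algebra of [FS], up to their boundary parameter, which only rescales structure constants by units. Indeed, decorated states are sums of pullbacks of the top coordinates of the modules $V^{\otimes i}\otimes V^{*\otimes j}$. The boundary relations of [FS] describe the webs killed by these coordinates, as in the clasped web spaces of [Ku]. This comparison is not used in the proofs.

### 2.3. Networks

Suppose $\partial\Sigma\ne\emptyset$. A *spine* is a graph $\Gamma\subset\Sigma$, with oriented edges, of which $\Sigma$ is a regular neighbourhood. We require that it meet $\partial\Sigma$ exactly in the marked points, and that these be vertices. For a vertex $u$, let $H_u$ be $H_0$, $H_{\rm st}$ or $H_{\rm dec}$ according as $u$ is interior, stated or decorated.

A *network* assigns an object $X_e$ to each edge $e$ and an element
$$f_u\in H_u\Big(\bigotimes_{h\text{ at }u}X_h\Big)$$
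to each vertex $u$. The two half-edges $h$ of $e$ have colours $X_h=X_e$ and $X_h=X_e^*$. At each vertex we fix a linear order compatible with the planar order.

We use the standard cutting theorem ([Wa], [Co], [GuJS, §2]), which holds for any ribbon category of colours.

**(Cut)** *The skein module is generated by networks. The only relations are multilinearity in the $f_u$ and sliding a morphism from one end of an edge to the other.*

### 2.4. The dual canonical basis

Fix a reduced word $(i_1,\dots,i_\nu)$ for $w_0$. For $a\in\mathbb N^\nu$ put $F^{(a)}=F_{i_1}^{(a_1)}\cdots F_{i_\nu}^{(a_\nu)}$. Order $\mathbb N^\nu$ lexicographically.

Let $B^*$ be the dual canonical basis of the graded $\mathbb A$-dual of $U^-$. For $b\in B^*$ put
$$l_i(b)=\max\{n:b(F_i^nU^-)\ne0\},\qquad r_i(b)=\max\{n:b(U^-F_i^n)\ne0\}.$$
The following facts are in [Lu1, §14.3], [Lit] and [BZ, §3].

- **(B1)** The spaces $F_i^nU_K^-$ and $U_K^-F_i^n$ are spanned by subsets of the canonical basis.
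- **(B2)** For $b\in B^*$, the largest $a$ with $b(F^{(a)})\neq0$ is its string $s(b)$, and $b(F^{(s(b))})=1$. The map $s$ is a bijection onto the lattice points of a rational polyhedral cone.
- **(B3)** Both $l_i(b)$ and $r_i(b)$ are homogeneous, rational, piecewise-linear functions of $s(b)$.

## 3. Proof of Theorem A

Choose a spine whose vertices have valence one or three. Interior vertices of valence one are allowed.

A network has *type* $\lambda=(\lambda_e)$ if each $X_e$ is a $\lambda_e$-object. It is *standard* if $X_e=T(\lambda_e)$ for all $e$. Let $\lambda_h$ be the highest weight of $X_h$, and put $|\lambda|=\sum_e|\lambda_e|$. Define
$$C_u(\lambda)=H_u\Big(\bigotimes_{h\text{ at }u}\Delta(\lambda_h)\Big).$$
Restricting each $f_u$ gives the *symbol* of the network, an element of $\bigotimes_u C_u(\lambda)$. In this section, "unit" means a unit of $\mathbb A$.

### 3.1. Spanning

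**Lemma 1.** *(a) The functors $H_u$, and $\mathrm{Hom}_U(-,X)$ for $X$ tilting, are exact on short exact sequences of Weyl-filtered modules.*

*(b) Every Weyl-filtered module $Q$ embeds, with Weyl-filtered cokernel, in a finite direct sum of modules $T(\kappa)$ of height at most that of $Q$.*

*Proof.* Part (a) follows from (W2), or from freeness in the case of $H_{\rm st}$.

For (b), use induction on the length of a Weyl filtration. Suppose $Q/Q'=\Delta(\kappa)$, and let $Q'\hookrightarrow T'$ be an embedding of the required kind. By (a) it extends to $Q\to T'$. Combine this with $Q\to\Delta(\kappa)\subset T(\kappa)$. The resulting map $Q\to T'\oplus T(\kappa)$ is injective, and its cokernel is an extension of $T(\kappa)/\Delta(\kappa)$ by $T'/Q'$. ∎

**Lemma 2.** *Standard networks span $\mathrm{Sk}(\Sigma)$. For standard networks of type $\lambda$, each restriction map $H_u(\bigotimes X_h)\to C_u(\lambda)$ is surjective. A linear combination of such networks with zero symbol is a combination of standard networks of types $\lambda'$ with $|\lambda'|<|\lambda|$.*

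*Proof.* For $X\in\mathcal T$, the embedding of Lemma 1(b) splits by Lemma 1(a). So $\mathrm{id}_X$ is a sum of maps factoring through the $T(\kappa)$, and (Cut) gives the first claim. The second follows from Lemma 1(a), (W1) and (W3).

By right exactness of the tensor product, it suffices to prove the third claim for a network in which one $f_u$ restricts to zero.

Suppose $u$ is trivalent. Write $\Delta_j\subset X_j$ for the three Weyl submodules, and put $Q_j=X_j/\Delta_j$. The restriction of $f_u$ to $X_1\otimes\Delta_2\otimes\Delta_3$ descends to $Q_1\otimes\Delta_2\otimes\Delta_3$. By Lemma 1(a) it extends to an invariant functional on $Q_1\otimes X_2\otimes X_3$. Subtract this extension from $f_u$.

The restriction of the remainder to $X_1\otimes X_2\otimes\Delta_3$ descends to $X_1\otimes Q_2\otimes\Delta_3$. Extend and subtract again. What is left factors through $X_1\otimes X_2\otimes Q_3$.

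We may therefore assume that $f_u$ factors through $X_h\to Q_h$ in one slot $h$. At a univalent vertex this holds from the start. Embed $Q_h$ as in Lemma 1(b) and extend the functional once more. Then $f_u$ is a sum of functionals factoring through morphisms $X_h\to T(\kappa)$ with $|\kappa|<|\lambda_h|$. Sliding these morphisms along the edge lowers its height. The first step of the proof makes the resulting networks standard without raising heights. ∎

### 3.2. Bases at a vertex

Let $\eta$ and $\xi$ denote generators of the highest and lowest weight lines of a Weyl module, a dual Weyl module or a $\lambda$-object. For a vertex functional $f$ and $a\in\mathbb N^\nu$, put
$$f[a]=f(F^{(a)}\eta)\qquad\text{or}\qquad f[a]=f(\xi_1\otimes F^{(a)}\eta_2\otimes\eta_3),$$
according as the valence is one or three. Changing the generators multiplies these numbers by a unit.

**Lemma 3.** *The module $C_u(\lambda)$ has an $\mathbb A$-basis $(f_a)$, indexed by a finite set $S_u(\lambda)\subset\mathbb N^\nu$, such that $f_a[a]=1$ and $f_a[a']=0$ for $a'>a$. The pairs $(\lambda,a)$ with $a\in S_u(\lambda)$ are the lattice points of a finite union of rational polyhedral cones.*

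*Proof.* Let $u$ be trivalent. For $x\in U^-$ put $\bar f(x)=f(\xi_1\otimes x\eta_2\otimes\eta_3)$.

First work over $K$. The map $f\mapsto f(\xi_1\otimes-)$ identifies $C_u(\lambda)_K$ with the $U^-$-invariant functionals on $(\Delta_2\otimes\Delta_3)_K$ supported in weight $\lambda_1^*$. Recall that
$$\Delta(\kappa)_K=U_K^-\Big/\sum_iU_K^-F_i^{\langle\kappa,\alpha_i^\vee\rangle+1}.$$
Use the antipode to move $U^-$ from the third factor to the second. This shows that $f\mapsto\bar f$ identifies $C_u(\lambda)_K$ with the functionals of degree $\lambda_2+\lambda_3-\lambda_1^*$ that vanish on
$$\sum_iU_K^-F_i^{\langle\lambda_2,\alpha_i^\vee\rangle+1}+\sum_iF_i^{\langle\lambda_3,\alpha_i^\vee\rangle+1}U_K^-.$$

The subset $\xi_1\otimes\Delta_2\otimes\eta_3$ generates $\Delta_1\otimes\Delta_2\otimes\Delta_3$ over $U$: apply $U^-$ to obtain $\xi_1\otimes\Delta_2\otimes\Delta_3$, and then apply $U^+$. Hence $f$ is $\mathbb A$-valued if and only if $\bar f$ is. By (B1), a basis of $C_u(\lambda)$ is given by the $b\in B^*$ satisfying
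$$\sum_js(b)_j\alpha_{i_j}=\lambda_2+\lambda_3-\lambda_1^*,\qquad r_i(b)\le\langle\lambda_2,\alpha_i^\vee\rangle,\qquad l_i(b)\le\langle\lambda_3,\alpha_i^\vee\rangle$$
for all $i$.

At a stated vertex, the basis consists of the $b$ with $r_i(b)\le\langle\lambda_h,\alpha_i^\vee\rangle$ for all $i$. At a decorated vertex, it is the single element with string $0$. The same holds at an interior univalent vertex if $\lambda_h=0$, and otherwise $C_u(\lambda)=0$.

In every case, index the basis by strings and apply (B2) and (B3). ∎

### 3.3. Coordinates

Let $\mathbf S$ be the skein module over $K$ in which all finite-dimensional modules are allowed as colours and all marked points are stated. There is a natural map $\mathrm{Sk}(\Sigma)\to\mathbf S$. By (Cut) and semisimplicity,
$$\mathbf S=\bigoplus_\lambda\mathbf S_\lambda,$$
where $\mathbf S_\lambda$ is the tensor product of the vertex spaces for the colours $X_e=\Delta(\lambda_e)_K$.

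For $a=(a_u)$, define a linear functional $x\mapsto x[\lambda,a]$ on $\mathbf S$ as follows. Project to $\mathbf S_\lambda$, and send $\bigotimes f_u$ to $\prod f_u[a_u]$. Here we use the integral extremal vectors of $\Delta(\lambda_e)$ and $\Delta(\lambda_e)^*$.

Order the pairs $(\lambda,a)$ first by $|\lambda|$, then lexicographically by $\lambda$, and then lexicographically by $a$. This order is compatible with addition.

**Lemma 4.** *Let $w$ be a network of type $\lambda$. Then $w[\lambda',a]=0$ unless $\lambda'=\lambda$ or $|\lambda'|<|\lambda|$. Moreover, $w[\lambda,a]$ is a unit times $\prod_uf_u[a_u]$.*

*Proof.* On each edge, let $\iota:\Delta(\lambda_e)_K\to (X_e)_K$ be the inclusion, and let $\sigma$ be its equivariant retraction. By (W3), both maps are isomorphisms on the integral highest and lowest weight lines, and so is $\sigma^*$. The difference $\mathrm{id}-\iota\sigma$ factors through simple modules of smaller height. Slide $\iota$ to one end of the edge and $\sigma$ to the other. ∎

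**Lemma 5.** *If $w,w'$ are networks of types $\lambda,\lambda'$, then $ww'$ is a network of type $\lambda+\lambda'$. There are units $c_{s,t}$ such that*
$$(ww')[\lambda+\lambda',a]=\sum_{s+t=a}c_{s,t}\,w[\lambda,s]\,w'[\lambda',t].$$

*Proof.* Move the two strands over each edge side by side, and regard them as one strand coloured by the tensor product. This gives a network of type $\lambda+\lambda'$. By Lemma 4, it suffices to prove the corresponding formula at each vertex.

Exchanging the two strands on a half-edge precomposes the vertex functional with a braiding. This is an isomorphism over $\mathbb A$, so it changes the numbers $f[a]$ only by a unit. We may therefore choose the order of the two strands separately on each half-edge.

The coproduct formula for divided powers gives
$$F^{(a)}(\eta\otimes\eta')=\sum_{s+t=a}(\text{unit})\,F^{(s)}\eta\otimes F^{(t)}\eta'. \tag{2}$$
This settles the univalent vertices.

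For one of the two signs of crossing, the braiding is the composite of the flip, a diagonal operator whose entries are powers of $v$, and an operator in $1+\sum_{\beta>0}U^-_{-\beta}\otimes U^+_\beta$. For weight vectors $y,z$, this crossing sends $y\otimes z$ to a unit times $z\otimes y$ whenever $y$ is lowest or $z$ is highest.

At a trivalent vertex, order the strands as $X_1,X_1',X_2,X_2',X_3,X_3'$. The new functional is $f_u\otimes f_u'$ precomposed with three crossings, which exchange the pairs
$$(X_1',X_2),\qquad (X_2',X_3),\qquad (X_1',X_3).$$
In each crossing the left strand passes under. If we instead put the primed strand first on all three half-edges, the left strand passes over in each crossing. So one of these two orders gives the sign described above. The two cases are symmetric, and we write out the first.

By (2), we must evaluate on the vectors
$$\xi_1\otimes\xi_1'\otimes F^{(s)}\eta_2\otimes F^{(t)}\eta_2'\otimes\eta_3\otimes\eta_3'.$$
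Each of the three crossings has a lowest vector on its left or a highest vector on its right. The value is therefore a unit times $f_u[s]f_u'[t]$. ∎

### 3.4. Conclusion

Put
$$\Lambda=\{(\lambda,a):a_u\in S_u(\lambda)\text{ for all }u\}.$$
Only finitely many elements have a given value of $|\lambda|$, so $\Lambda$ is well ordered.

For $k=(\lambda,a)\in\Lambda$, choose a standard network $b_k$ of type $\lambda$ whose vertex functionals extend the $f_{a_u}$. By Lemma 2 and induction on $|\lambda|$, the $b_k$ span $\mathrm{Sk}(\Sigma)$.

By Lemmas 3 and 4, $b_k[k]$ is a unit and all larger coordinates of $b_k$ vanish. Consider a nontrivial combination $\sum c_jb_j$, and let $k$ be the largest index with $c_k\ne0$. Its largest nonzero coordinate is at $k$ and equals a unit times $c_k$. We call $k$ its *leading exponent*. It follows that the $b_k$ form a basis and that $\mathrm{Sk}(\Sigma)$ embeds in $\mathbf S$.

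By Lemmas 4 and 5, the largest nonzero coordinate of $b_kb_{k'}$ is at $k+k'$ and is a unit. Hence $k+k'\in\Lambda$, and (1) holds.

Finally, by Lemma 3 the monoid $\Lambda$ is the set of lattice points of a finite union of rational polyhedral cones. It is therefore saturated, and it is finitely generated by Gordan's lemma. So it is the set of lattice points of a single rational polyhedral cone. This proves Theorem A. ∎

## 4. Proof of Theorem B, and integral forms

First suppose $\partial\Sigma\neq\emptyset$. The basis and formula (1) survive any base change. Comparing leading terms proves part 3.

Let $k_1,\dots,k_r$ generate $\Lambda$. Put $x_i=b_{k_i}$, and give $x_i$ degree $k_i$. By (1), a word of degree $k$ in the $x_i$ equals a unit times $b_k$ plus lower terms. Hence any choice of one ordered monomial in each degree is a basis.

The commutative monoid $\Lambda$ is finitely presented, by Rédei's theorem. Each of its defining relations, including the commutation relations, equates two words of the same degree. Lift it to a relation in $\mathrm{Sk}(\Sigma)$ saying that one word is a unit times the other plus words of smaller degree.

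In the algebra defined by these finitely many relations, any two words of the same degree agree up to a unit and words of smaller degree. By induction, the chosen monomials span this algebra. They map to a basis of $\mathrm{Sk}(\Sigma)$, so the two algebras are isomorphic. This proves part 1.

For a left or right ideal of $\mathrm{Sk}_R(\Sigma)$, the leading terms of its elements span an ideal of the monoid ring $R[\Lambda]$, by (1). Two nested ideals with the same leading terms are equal, since $\Lambda$ is well ordered. If $R$ is Noetherian then so is $R[\Lambda]$, and part 2 follows.

Now let $\Sigma$ be closed, and let $\Sigma^\circ$ be the complement of an open disc. The map $\mathrm{Sk}(\Sigma^\circ)\to\mathrm{Sk}(\Sigma)$ is surjective. Its kernel is finitely generated, by part 2 over $\mathbb A$. Parts 1 and 2 follow by base change. ∎

### Adding a stated point

Let $\Sigma$ be unmarked with nonempty boundary, and add one stated point $m$. Use the same spine for both surfaces, shortening the edge at $m$ in the unmarked case. Let $\Lambda_0\subset\Lambda$ be the submonoid on which that edge has weight zero. We may choose the bases so that
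$$\mathrm{Sk}(\Sigma)=\bigoplus_{k\in\Lambda_0}\mathbb Ab_k\ \subset\ \bigoplus_{k\in\Lambda}\mathbb Ab_k=\mathrm{Sk}(\Sigma,m). \tag{3}$$

### The coordinate algebra

Let $O$ be Lusztig's integral coordinate algebra [Lu2]. It consists of the matrix coefficients over $K$ that take values in $\mathbb A$ on $\dot U$. It is free, and it specializes at $v=1$ to $\mathbb Z[G]$. For a principal ideal domain $R$, the algebra $O_R$ is the coend of the category of integrable $U_R$-modules that are free of finite rank. In other words, it is spanned by their matrix coefficients, subject only to bilinearity and naturality.

Let $\mathbb B$ be the disc with two stated points, with a single edge as its spine. A network on $\mathbb B$ defines a matrix coefficient.

**Lemma 6.** *This map $\mathrm{Sk}(\mathbb B)\to O$ is bijective. Let $O_{\le n}$ be the span of the basis elements with $|\lambda|\le n$. Then every matrix coefficient of an integrable $U_R$-module of height at most $n$ lies in $O_{\le n}\otimes R$.*

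*Proof.* Injectivity is the embedding into $\mathbf S=O_K$.

Suppose the Peter–Weyl components of $\phi\in O$ have height at most $n$, and let $|\lambda|=n$. The values $\phi(x1_\lambda y)$, for $x\in U^-$ and $y\in U^+$, depend only on the $\lambda$-component of $\phi$, and they determine it. They define an $\mathbb A$-valued bilinear form on $\Delta(\lambda)\times\Delta(\lambda^*)$.

For a network of type $\lambda$, this form is its symbol. The symbols of the $b_k$ of type $\lambda$ are a basis of all such forms. Subtracting a combination of the $b_k$ and using induction on $n$ proves surjectivity.

After base change, the same values detect the part of greatest height of an element of $O_R$. They vanish on matrix coefficients of a module that has no weight $\lambda$. This proves the second claim. ∎

Apply (Cut) to a spine consisting of $r$ loops at $m$. With Lemma 6, this gives an isomorphism of $\mathbb A$-modules
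$$\mathrm{Sk}(\Sigma,m)\cong O^{\otimes r}. \tag{4}$$
Extend scalars to $\mathbb C[v^{\pm1}]$ and apply the holonomy isomorphism of [BFR1]. Then (4) identifies $\mathrm{Sk}(\Sigma,m)$ with the integral graph algebra, and (3) identifies $\mathrm{Sk}(\Sigma)$ with its invariant subalgebra. By Theorem B, both are finitely generated and Noetherian in every genus.

## 5. Proof of Theorem C

Let $\Sigma$ be closed of genus $g\geq2$. Put a stated point $m$ on $\partial\Sigma^\circ$, and let $C$ be a collar of this boundary. Write
$$S=\mathrm{Sk}(\Sigma),\quad A^0=\mathrm{Sk}(\Sigma^\circ),\quad A=\mathrm{Sk}(\Sigma^\circ,m),\quad E=\mathrm{Sk}(C,m).$$
Inclusion gives a homomorphism $\mu:E\to A$. Filling the unmarked boundary circle of $C$ with a disc gives a homomorphism $\epsilon:E\to\mathbb A$. Put
$$I=\ker\epsilon,\qquad M=A/A\mu(I)=A\otimes_E\mathbb A,\qquad N=\ker(A^0\to S).$$

Closed skeins can be pushed off the collar, so $A^0$ commutes with $\mu(E)$. Right multiplication by an element of $A^0$ therefore induces an endomorphism of the left $A$-module $M$. We show that $S$ embeds generically in $M$, and that nonzero endomorphisms of $M$ are injective at suitable roots of unity.

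### 5.1. A generic embedding

Let $\mathrm{pr}:A_K\to A_K^0$ replace a state by its invariant part, regarded as a coupon. In $\mathbf S$, this map deletes the summands with nonzero weight on the edge at $m$.

The next lemma is the usual description of $S_K$ by Hamiltonian reduction [BBJ, BFR1, GuJS]. We include the argument.

**Lemma 7.** *$N_K\subset A_K\mu(I)$ and $\mathrm{pr}(A_K\mu(I))\subset N_K$.*

*Proof.* We obtain $\Sigma\times[0,1]$ from $\Sigma^\circ\times[0,1]$ by attaching a 2-handle along the boundary circle, below the marking. Attaching the same handle to $C\times[0,1]$ induces $\epsilon$, because the attaching circle can be moved across $C\times\{0\}$ to the unmarked side. Thus $A_K\mu(I)$ vanishes once the handle is attached. Replacing states by their invariant parts gives the second inclusion.

By general position, $N$ is spanned by differences $w-w'$, where $w'$ results from sliding a strand of $w$ over the handle. Pull a small arc of that strand along the sliding band into the bottom layer of the collar. Push its two ends to the marking, and cut them there by inserting a basis and its dual basis as states. This gives
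$$w=\sum_j x_j\mu(\alpha_j),\qquad w'=\sum_jx_j\mu(\alpha_j'),$$
where the stated arc $\alpha_j'$ is the handle slide of $\alpha_j$. Hence $\alpha_j-\alpha_j'\in I$, which proves the first inclusion. ∎

**Lemma 8.** *There is a nonzero $f\in\mathbb A$ such that $S[1/f]$ and $M[1/f]$ are free over $\mathbb A[1/f]$, and $A^0\to M$ induces a split injection $S[1/f]\to M[1/f]$.*

*Proof.* Use the bases (3). Let $\mathcal L\subset\Lambda$ and $\mathcal L_0\subset\Lambda_0$ be the sets of leading exponents of the nonzero elements of $A\mu(I)$ and $N$, respectively. These sets do not change on extending scalars to $K$.

If the leading exponent of $x$ lies in $\Lambda_0$, then $\mathrm{pr}(x)$ has the same leading exponent. So Lemma 7 gives $\mathcal L_0=\mathcal L\cap\Lambda_0$.

By (1), the sets $\mathcal L$ and $\mathcal L_0$ are ideals of the finitely generated monoids $\Lambda$ and $\Lambda_0$. They are therefore finitely generated. Choose elements of $A\mu(I)$ and $N$ realizing their generators, and let $f$ be the product of the leading coefficients.

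After inverting $f$, division by these elements shows that $\{b_k:k\in\Lambda\setminus\mathcal L\}$ is a basis of $M[1/f]$. Likewise, $\{b_k:k\in\Lambda_0\setminus\mathcal L\}$ is a basis of $S[1/f]$.

By Lemma 7 the image of $N$ in $M$ is torsion, so it vanishes in $M[1/f]$. The induced map sends the second basis to a subset of the first. ∎

### 5.2. The classical fibre

Put $d=\dim G$. Let $c:G^{2g}\to G$ be the boundary word, a product of $g$ commutators. Let $Y=c^{-1}(1)$, regarded as a scheme over $\mathbb Z$.

Since $G$ is simply connected and $g\ge2$, the scheme $Y_{\mathbb C}$ is irreducible [Li]. The map $c$ is smooth at representations with Zariski dense image [Go]. Such representations exist because $\pi_1\Sigma$ surjects onto a free group of rank two. So $Y_{\mathbb C}$ has codimension $d$ and is a generically reduced local complete intersection. It is therefore integral.

By spreading out, we may choose $p_0>\max(3,D)$ such that the following hold for every prime $p\ge p_0$:

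- $Y$ is flat over $\mathbb Z_{(p)}$;
- $Y_{\mathbb F_p}$ is geometrically integral;
- $f$ does not vanish at any nontrivial root of unity of $p$-power order.

### 5.3. Roots of unity of prime power order

Let $\ell=p^j$ with $p\ge p_0$ and $j\geq1$. Let $L$ be a number field in which $v$ is specialized to a primitive $\ell$-th root of unity. Let $R$ be the localization of its ring of integers at a prime over $p$, with uniformizer $\pi$ and residue field $\mathbb F$. Then $v\equiv1\pmod\pi$. Put $Z_0=R[G]$ and $Z=R[G^{2g}]$.

**Lemma 9.** *There are homomorphisms $Z_0\to E_R$ and $Z\to A_R$ with central images and the following properties.*

*(a) They intertwine $c^*$ with $\mu$, and evaluation at $1$ with $\epsilon$.*

*(b) Modulo $\pi$ we have $E_{\mathbb F}=\mathbb F[G]$, $A_{\mathbb F}=\mathbb F[G^{2g}]$ and $M_{\mathbb F}=\mathbb F[Y]$. The two homomorphisms become pullback by the $\ell$-power Frobenius.*

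*(c) $E_R$ is a finite $Z_0$-module, $A_R$ is a finite $Z$-module, and $A_L$ is a projective $Z_L$-module.*

*Proof.* By (Cut) and (4), the algebras $E_R$ and $A_R$ do not change if we allow as colours all integrable $U_R$-modules that are free of finite rank. Indeed, for either category of colours the skein module is the same tensor power of $O_R$. With ordinary $G_R$-modules as colours, holonomy identifies the corresponding skein algebras with $Z_0$ and $Z$.

Lusztig's quantum Frobenius is defined over $R$ [Lu1, 35.1.9–35.1.10]. Pullback along it is a tensor functor from $G_R$-modules to $U_R$-modules. It preserves the underlying $R$-modules and multiplies weights by $\ell$.

A pulled-back module has trivial twist, and its braiding with any module is the flip. To see this, note that the Cartan factors are trivial because $v^\ell=1$. In the quasi-$R$-matrix, the $n$-th divided power of a root vector can act on such a module only if $\ell\mid n$. For $n>0$ its coefficient then contains a vanishing quantum factorial.

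Recolouring skeins by this functor thus gives homomorphisms with central images. They are natural for inclusions of surfaces, which proves (a). Modulo $\pi$, all braidings are flips and the functor is the $j$-th Frobenius twist. This proves (b).

Under (4), these central actions are the factorwise actions of $R[G]$ on $O_R$. The module $O_L$ is projective over $L[G]$ by [DL, Theorem 7.2]. It remains to prove that $O_R$ is finite over $R[G]$.

Use the filtration by the $O_{\le n}$, which is multiplicative and has finite free graded pieces. By Lemma 6, the Frobenius map sends $R[G]_{\le n}$ into $(O_R)_{\le \ell n}$. By Theorem A for $\mathbb B$, the commutative algebra $\mathrm{gr}\,\mathbb F[G]$ is finitely generated. It is therefore a finite module over its subring of $\ell$-th powers. Lift a finite set of homogeneous module generators. By Nakayama's lemma in each degree, the lifts generate $\mathrm{gr}\,O_R$ over $\mathrm{gr}\,R[G]$. Hence they generate $O_R$ over $R[G]$. ∎

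**Proposition 10.** *Every nonzero $A_L$-endomorphism of $M_L$ is injective.*

*Proof.* Let $I_0\subset Z_0$ be the ideal of $1\in G$, and let $J=c^*(I_0)Z$ be the ideal of $Y$. By Lemma 9, $M_R$ is a finite module over $Z/J=R[Y]$.

*Step 1: a resolution of length $d$.* Put $\mathfrak m=(\pi,I_0)\subset Z_0$ and $E'=(E_R)_{\mathfrak m}$. This ring is finite over the local ring $(Z_0)_{\mathfrak m}$. So it is Noetherian, and $\pi$ lies in its Jacobson radical. It has no $\pi$-torsion, by Theorem A. Since Frobenius is a finite homeomorphism, $E'/\pi$ is the local ring of $G_{\mathbb F}$ at $1$. This is regular of dimension $d$.

Resolve the $E'$-module $R$ by finite free modules, and let $\Omega$ be the $d$-th syzygy. Modulo $\pi$ this is a resolution of $\mathbb F$, so $\Omega/\pi$ is free. Lift a basis. By Nakayama's lemma, it defines a surjection from a free module onto $\Omega$. Since $\Omega$ has no $\pi$-torsion, the kernel vanishes modulo $\pi$, and hence vanishes. Thus $R$ has a resolution $P_\bullet$ of length at most $d$ by finite free $E'$-modules.

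*Step 2: $M_L$ is torsion-free over $L[Y]$.* Let $\mathfrak q\subset Z_L$ be an associated prime of $M_L$. It contains $J_L$. For $s\in Z_0\setminus\mathfrak m$ we have $c^*s\equiv s(1)\pmod J$ with $s(1)\in R^\times$, so $c^*s\notin\mathfrak q$. We may therefore form the complex
$$(A_L)_{\mathfrak q}\otimes_{E'}P_\bullet.$$

By Lemma 9(c), this is a complex of finite free modules over the regular local ring $(Z_L)_{\mathfrak q}$. Its zeroth homology is $(M_L)_{\mathfrak q}$. Elements of $I_0$ are central and kill $R$, so they act null-homotopically on $P_\bullet$. Hence all the homology is killed by $J_L$, which has grade $d$.

The Peskine–Szpiro acyclicity lemma [BH, §1.4] says that a finite free complex of length at most $d$, whose homology is killed by an ideal of grade $d$, is exact in positive degrees. Thus $(M_L)_{\mathfrak q}$ has projective dimension at most $d$. It has depth zero, so the Auslander–Buchsbaum formula gives $\mathrm{ht}\,\mathfrak q\le d$. Since $J_L$ is prime of height $d$, we get $\mathfrak q=J_L$.

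*Step 3: generic simplicity.* The ideal $\mathfrak p=(\pi,J)\subset Z$ is prime. The ring $(Z/J)_{\mathfrak p}$ is a discrete valuation ring with uniformizer $\pi$ and fraction field $L(Y)$. By Lemma 9(b),
$$(M_R)_{\mathfrak p}/\pi=\mathbb F(Y).$$
The ring $(A_R)_{\mathfrak p}$ acts here through a surjection onto the field $\mathbb F(Y)$, so this module is simple.

Let $\overline M$ be the quotient of $(M_R)_{\mathfrak p}$ by its $\pi$-torsion. It is finite and free over the valuation ring. Let $W$ be a nonzero $(A_R)_{\mathfrak p}[1/\pi]$-submodule of $\overline M[1/\pi]$. Then $W\cap\overline M$ has nonzero image in $\overline M/\pi$. By simplicity, this image is all of $\overline M/\pi$. Nakayama's lemma gives $W\supset\overline M$. Hence the module
$$\overline M[1/\pi]=M_L\otimes_{L[Y]}L(Y)$$
has no proper nonzero submodule.

By Step 2, $M_L$ embeds in this module. A nonzero endomorphism of $M_L$ thus extends to a nonzero endomorphism of a simple module, and so it is injective. ∎

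### 5.4. End of the proof

Let $L$ be as in §5.3. Suppose $a,b\in A_L^0$ have nonzero images in $S_L$. By Lemma 8, their images $\bar a,\bar b\in M_L$ are nonzero. Right multiplication by $b$ is an endomorphism of $M_L$ taking $\bar1$ to $\bar b$, so it is injective by Proposition 10. Thus $\overline{ab}\neq0$, and $ab$ has nonzero image in $S_L$. So $S_L$ has no zero divisors.

Now let $\Bbbk$ be as in Theorem C, and suppose $ab=0$ with $a,b\in S_\Bbbk$ nonzero. Expand $a$ and $b$ in the basis of Lemma 8. Let $R'\subset\Bbbk$ be the algebra generated over $\mathbb Q[v^{\pm1},1/f]$ by their nonzero coefficients and the inverses of these coefficients. By freeness, $ab=0$ already in $S_{R'}$.

There is a maximal ideal of $R'$ modulo which $v$ has order $p^j$, with $p\ge p_0$ and $j\ge1$. If $v$ is already such a root of unity, any maximal ideal works. If $v$ is transcendental, Chevalley's theorem shows that the image of $\mathrm{Spec}\,R'\to\mathrm{Spec}\,\mathbb Q[v^{\pm1}]$ omits only finitely many points. It therefore contains a root of unity of large prime order.

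The residue field $L$ is a number field. The images of $a$ and $b$ in $S_L$ are nonzero and have product zero, a contradiction.

Finally, $S_\Bbbk\ne0$, since embedding $\Sigma\times[0,1]$ in a ball evaluates the empty skein to $1$. It is Noetherian by Theorem B, and a Noetherian domain is an Ore domain. ∎

## 6. Proof of Proposition D

Sikora's algebra is spanned by links. Indeed, a web has equally many sinks and sources, and a defining relation removes them in pairs [Si].

Specialize $q^{1/n}$ to $1$. Let $\mathcal R$ be a commutative $\mathbb F_2$-algebra and $\varrho:\pi_1\Sigma\to SL_n(\mathcal R)$ a representation. Tensor contraction defines a homomorphism from the skein algebra to $\mathcal R$. Its image is the subring generated by the traces of $\varrho$.

Take $\mathcal R=\mathbb F_2[t^{\pm1},\delta]/(\delta^2)$ and
$$h=\mathrm{diag}\big(t(1+\delta),\ t,\ t^{-1}(1+\delta),\ t^{-1},\ 1,\dots,1\big)\in SL_n(\mathcal R).$$
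Let $\varrho$ be a surjection $\pi_1\Sigma\to\mathbb Z$ followed by $k\mapsto h^k$. Then
$$\mathrm{tr}\,h^k=(n-4)+k\,\delta\,(t^k+t^{-k}).$$
The image is therefore
$$\mathbb F_2\ \oplus\bigoplus_{k>0\text{ odd}}\mathbb F_2\,\delta(t^k+t^{-k}).$$
This is a commutative local ring whose maximal ideal has square zero and infinite dimension. It is neither Noetherian nor finitely generated, so the same is true of the skein algebra. ∎

## References

- [AST] H. H. Andersen, C. Stroppel, D. Tubbenhauer, *Cellular structures using $U_q$-tilting modules*, Pacific J. Math. 292 (2018).
- [BBJ] D. Ben-Zvi, A. Brochier, D. Jordan, *Quantum character varieties and braided module categories*, Selecta Math. 24 (2018).
- [BFR1] S. Baseilhac, M. Faitg, P. Roche, *Noetherian and affine properties of quantum moduli and $\mathfrak g$-skein algebras*, arXiv:2302.00396.
- [BFR2] S. Baseilhac, M. Faitg, P. Roche, *On the structure and representations of quantum graph algebras at roots of unity*, arXiv:2601.08789.
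- [BH] W. Bruns, J. Herzog, *Cohen–Macaulay Rings*, Cambridge University Press, 1993.
- [Bu] D. Bullock, *A finite set of generators for the Kauffman bracket skein algebra*, Math. Z. 231 (1999).
- [BZ] A. Berenstein, A. Zelevinsky, *Tensor product multiplicities, canonical bases and totally positive varieties*, Invent. Math. 143 (2001).
- [Ca] P. Caldero, *Toric degenerations of Schubert varieties*, Transform. Groups 7 (2002).
- [CKM] S. Cautis, J. Kamnitzer, S. Morrison, *Webs and quantum skew Howe duality*, Math. Ann. 360 (2014).
- [Co] J. Cooke, *Excision of skein categories and factorisation homology*, Adv. Math. 414 (2023).
- [DL] C. De Concini, V. Lyubashenko, *Quantum function algebra at roots of 1*, Adv. Math. 108 (1994).
- [DS] D. Douglas, Z. Sun, *Tropical Fock–Goncharov coordinates for $SL_3$-webs on surfaces I*, arXiv:2011.01768.
- [El] B. Elias, *Light ladders and clasp conjectures*, arXiv:1510.06840.
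- [FS] C. Frohman, A. Sikora, *$SU(3)$-skein algebras and webs on surfaces*, arXiv:2002.08151.
- [GaJS] I. Ganev, D. Jordan, P. Safronov, *The quantum Frobenius for character varieties and multiplicative quiver varieties*, arXiv:1901.11450.
- [Go] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).
- [GuJS] S. Gunningham, D. Jordan, P. Safronov, *The finiteness conjecture for skein modules*, arXiv:1908.05233.
- [Hi] V. Higgins, *Triangular decomposition of $SL_3$ skein algebras*, Quantum Topol. 14 (2023).
- [Ku] G. Kuperberg, *Spiders for rank 2 Lie algebras*, Comm. Math. Phys. 180 (1996).
- [Li] J. Li, *The space of surface group representations*, Manuscripta Math. 78 (1993).
- [Lit] P. Littelmann, *Cones, crystals, and patterns*, Transform. Groups 3 (1998).
- [Lu1] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
- [Lu2] G. Lusztig, *Study of a $\mathbb Z$-form of the coordinate ring of a reductive group*, J. Amer. Math. Soc. 22 (2009).
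- [LY] T. Lê, T. Yu, *Quantum traces for $SL_n$-skein algebras*, arXiv:2303.08082.
- [Ma] C. Manon, *Newton–Okounkov polyhedra for character varieties and configuration spaces*, Trans. Amer. Math. Soc. 368 (2016).
- [PS] J. Przytycki, A. Sikora, *Skein algebras of surfaces*, arXiv:1602.07402.
- [Ro] R. Rouquier, *$q$-Schur algebras and complex reflection groups*, Mosc. Math. J. 8 (2008).
- [Si] A. Sikora, *Skein theory for $SU(n)$-quantum invariants*, Algebr. Geom. Topol. 5 (2005).
- [Wa] K. Walker, *TQFTs*, notes, 2006.
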